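\documentclass{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{TheoC}{Theorem C}
\newtheorem*{Coro}{Corollary}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\Y}{\mathrm{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\av}[1]{\langle #1 \rangle}

\begin{document}

\title[Polynomial modulations and vector-valued Fourier series]{Polynomial modulations and the growth \\ of vector-valued Fourier series}
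\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\X$ be a UMD Banach space and $K$ a Calder\'on-Zygmund kernel. We prove that
$$\sup_{\deg P \le D} \Big\| \int K(x,y) e^{iP(y)} f(y) \, dy \Big\|_\X$$
is bounded on $\X$-valued $L_p$ for $1<p<\infty$, both on $\R^d$ and on $\Z^d$. The discrete inequality appears to be new for scalar functions, and its proof yields a polynomial Wiener-Wintner theorem for the ergodic Hilbert transform. We also show that, in every Banach space, the partial sums of a Fourier series grow almost everywhere no faster than their operator norms.
\end{abstract}

\maketitle

\section*{Introduction}

The theorem of Carleson and Hunt \cite{C,Hun} says that the $L_p$ bounds for the Hilbert transform survive a supremum over all linear modulations. Sj\"olin \cite{Sj} extended it to singular integrals on $\R^d$, and Stein asked whether polynomial phases are also allowed. Stein and Wainger \cite{SW} treated polynomials without linear terms. The full conjecture was proved by Lie \cite{Lie} on the line and by Zorin-Kranich \cite{ZK} in every dimension. On $\Z^d$, Krause and Roos \cite{KR} and Krause \cite{Kr} obtained the analogue of the Stein-Wainger theorem by the circle method, again without linear terms.

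The vector-valued theory has developed more slowly. Rubio de Francia \cite{RdF} proved Carleson's theorem for UMD lattices and asked about general UMD spaces. Parcet, Soria and Xu \cite{PSX} showed that the partial sums are $o(\log\log n)$ almost everywhere in every such space, and Hyt\"onen and Lacey \cite{HL} proved convergence in interpolation spaces between a UMD space and a Hilbert space. Very recently, Chang, Jiao, Os\k{e}kowski and Wu \cite{CJOW} settled the Walsh case and Di Plinio \cite{DP} answered the original question. His theorem concerns linear modulations of H\"ormander-Mihlin multipliers on the line. Here we prove the polynomial theorem, in every dimension and every UMD space, in both the continuous and the discrete setting.

Banach spaces will be complex and nonzero, and polynomials will be real. By a Calder\'on-Zygmund kernel we mean a scalar function with $|K(x,y)| \lesssim |x-y|^{-d}$ and, for some $0<\eta\le 1$,
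$$|K(x,y)-K(x',y)| + |K(y,x)-K(y,x')| \lesssim \frac{|x-x'|^\eta}{|x-y|^{d+\eta}} \quad \mbox{if} \quad 2|x-x'| \le |x-y|,$$
whose truncations to $r<|x-y|<R$ define uniformly bounded operators on $L_2(\R^d)$.

\begin{TheoA}
Let $\X$ be a \emph{UMD} space, $K$ a Calder\'on-Zygmund kernel, $D \ge 1$ and $1<p<\infty$. Then
$$f \mapsto \sup_{\deg P \le D} \ \sup_{0<r<R<\infty} \Big\| \int_{r<|x-y|<R} K(x,y) e^{iP(y)} f(y) \, dy \Big\|_\X$$
is bounded from $L_p(\R^d;\X)$ to $L_p(\R^d)$. With a sum over $y \in \Z^d$ in place of the integral, it is bounded from $\ell_p(\Z^d;\X)$ to $\ell_p(\Z^d)$.
\end{TheoA}

The UMD property is necessary, already for $K(x,y)=1/(x-y)$ and $P=0$. As far as we know, the discrete statement is new even for scalar functions when $D \ge 2$. A variant of it gives the following result, whose version for flows and linear phases is due to Lacey and Terwilleger \cite{LT}.

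\begin{Coro}
Let $\tau$ be an invertible measure preserving transformation of a probability space $\Omega$ and let $f \in L_p(\Omega)$, $p>1$. Then for almost every $\omega$ the limit
$$\lim_{N \to \infty} \sum_{0<|k| \le N} \frac{e^{iP(k)}}{k} f(\tau^k \omega)$$
exists simultaneously for all polynomials $P$.
\end{Coro}

The method also answers the growth question of \cite{PSX}, for $f \in L_p$, with no hypothesis on the space. Write $S_nf$ for the $n$-th symmetric partial sum of the Fourier series of $f:\T \to \X$, and set
$$L_n(\X) = \max_{0 \le k \le n} \big\| S_k : L_2(\T;\X) \to L_2(\T;\X) \big\|.$$

\begin{TheoB}
For every Banach space $\X$ and $1<p<\infty$,
$$\Big\| \sup_{n \ge 0} \frac{\|S_nf\|_\X}{L_n(\X)} \Big\|_{L_p(\T)} \le C(p,\X) \, \|f\|_{L_p(\T;\X)}.$$
In particular, if $L_n(\X)$ is unbounded, then $\|S_nf(x)\|_\X = o(L_n(\X))$ almost everywhere for each $f \in L_p(\T;\X)$.
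\end{TheoB}

Taking $p=2$ shows that no nondecreasing sequence of smaller order can replace $L_n(\X)$ in this inequality. The bounded case is the UMD case.

All these results come from one principle: on a superreflexive space, polynomial modulations increase the norm of a singular integral by a bounded factor. To state it, let $K_s : \R^d \times \R^d \to \mathcal{L}(\X,\Y)$, $s \in \Z$, be operator-valued kernels, only finitely many of them nonzero. Let $T_s$ be the corresponding operators and $T=\sum_s T_s$. Assume that for some $A \ge 1$
\begin{itemize}
\item[(K1)] $\|K_s(x,y)\| \le 2^{-sd}$, and $K_s(x,y)=0$ if $|x-y| \ge 2^s$,
\item[(K2)] $\|K_s(x,y)-K_s(x',y')\| \le 2^{-s(d+\eta)} (|x-x'|+|y-y'|)^\eta$,
\item[(K3)] $\int_I \|Tg\|_\Y \le A|I|$ whenever $I$ is a dyadic cube and $\|g\|_\X \le \one_{3I}$.
\end{itemize}
Condition (K3) holds, with $A$ at most $3^d$ times the norm, if $T$ is bounded on some $L_r$. In the \emph{continuous case} we put $e_P(y)=e^{iP(y)}$. In the \emph{discrete case} we put $e_P(y) = e^{iP(\lfloor y \rfloor)}$, taking integer parts in each coordinate, and we require $K_s=0$ for $s<0$. Define
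$$\cC f(x) = \sup_{\deg P \le D} \ \sup_{a \le b} \Big\| \sum_{s=a}^b T_s(e_Pf)(x) \Big\|_\Y.$$

\begin{TheoC}
Let $\X$ be superreflexive, $\Y$ any Banach space and $1<p<\infty$. In both cases,
$$\|\cC f\|_{L_p(\R^d)} \le C(\X,d,D,\eta,p) \, A \, \|f\|_{L_p(\R^d;\X)}.$$
\end{TheoC}

No form of Carleson's theorem is used, so the proof also gives a short route to the scalar results of \cite{Lie,ZK}. The pointwise scheme goes back to Carleson, and was carried out for UMD spaces in \cite{PSX}. Measuring polynomials by their oscillation on cubes is the point of view of \cite{Lie,ZK}. The ideas that uniform convexity limits the number of tiles with a large coefficient, and that such a bound for single tiles is enough, appear in \cite{DP}; see also \cite{CJOW}. The bound in \cite{DP} relies on simultaneous Diophantine approximation of linear frequencies. Our new ingredient is an increment argument, Proposition \ref{Cover}, which compares two phases only at scales where they are about to become indistinguishable. At those scales a polynomial on $\Z^d$ behaves like one on $\R^d$, and no estimate for Weyl sums is needed.

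By continuity in $P$ and monotone convergence, we may restrict the supremum in $\cC$ to a finite set $\cQ$ of polynomials containing $0$. We shall prove the following claim. If $\|f\|_\X \le \one_F$ with $|F|<\infty$, then for each integer $j_0 \ge 1$ and each $t \ge 1$ there is a set $\Sigma$ such that
\begin{itemize}
\item $|\Sigma| \lesssim 2^{j_0}|F|$, and $|\Sigma| \lesssim e^{-t}|F|$ when $j_0=1$,
\item $\cC f(x) \lesssim A \, 2^{-j_0} (j_0^2+t)$ for all $x \notin \Sigma$.
\end{itemize}
Taking $j_0=1$ for large $\lambda$ and $t=1$ for small $\lambda$, we get $|\{\cC f > A\lambda\}| \le C_p \lambda^{-p}|F|$ for all $\lambda>0$ and $1<p<\infty$. Theorem C follows by restricted weak type interpolation, applied to the sublinear operator $\phi \mapsto \cC(\phi u)$ for a fixed function $u$ with $\|u\|_\X \le 1$.

Section \ref{S1} collects elementary facts on singular integrals and polynomials, and Section \ref{S2} contains the increment argument. We treat a fixed phase in Section \ref{S3} and prove the claim in Section \ref{S4}. Theorems A and B and the Corollary are deduced in Section \ref{S5}.

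\section{Singular integrals and polynomial phases}
\label{S1}

In Sections \ref{S1}--\ref{S4}, constants depend only on $\X,d,D$ and $\eta$. Dyadic cubes are half-open. The side of $I$ is $\ell(I)=2^{s(I)}$, its parent is $\widehat{I}$, and $I_s(x)$ is the cube of side $2^s$ containing $x$. We write $\av{g}_I$ for the mean of $g$ on $I$ and $\E_s g(x) = \av{g}_{I_s(x)}$. The Hardy-Littlewood maximal operator over all cubes is $M$. Note that $T_sg(x)$ depends only on the values of $g$ in $3I_s(x)$.

\begin{lemma} \label{Exp}
For a dyadic cube $I$ let $T_I^*g = \sup_{a \le b \le s(I)} \| \sum_{s=a}^b T_sg \|$. If $\|g\|_\infty \le 1$ and $t \ge 1$, then
$$\big| \{ x \in I : T_I^*g(x) > CAt \} \big| \lesssim e^{-t}|I|.$$
\end{lemma}

\begin{proof}
Put $u_J = \sum_{s \le s(J)} T_sg$. By (K1), $u_J = T(g\one_{3J}) + O(1)$ on $J$, so $\av{\|u_J\|}_J \lesssim A$. If $J \subset I$, then (K2) shows that $u_I-u_J$ has oscillation $O(1)$ on $J$. Hence the mean and the dyadic BMO norm of $\|u_I\|$ on $I$ are $O(A)$, and
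$$\|u_I(x)-u_J(x)\| \le \av{\|u_I\|}_J + CA \qquad (x \in J).$$
Every sum in $T_I^*g(x)$ is a difference of two vectors of the form $u_I(x)-u_J(x)$. Thus $T_I^*g$ is at most $CA$ plus twice the dyadic maximal function of $\|u_I\|\one_I$. The John-Nirenberg inequality gives $\av{\exp(c\|u_I\|/A)}_I \lesssim 1$. Jensen's inequality and the weak type $(1,1)$ bound finish the proof.
\end{proof}

In the continuous case we measure a polynomial of degree at most $D$ by
$$[P]_I = 3\sqrt{d} \, \ell(I) \sup_{3I} |\nabla P|.$$
In the discrete case, $[P]_I$ is the minimum of this expression over all $P-Z$, where $\deg Z \le D$ and $Z(\Z^d) \subset 2\pi\Z$. The minimum is attained, because these $Z$ form a lattice modulo constants, and $e_{P-Z}=e_P$. In both cases $[P-Q]_I$ is a pseudometric.

\begin{lemma} \label{Phases}
The following properties hold for dyadic cubes $I,J$.
\begin{itemize}
\item[i)] If $J \subset I$, then $[P]_J \le \frac{\ell(J)}{\ell(I)} [P]_I$. If $J \subset 3I$ and $\ell(J) \le \ell(I)$, then $[P]_I \lesssim \big( \frac{\ell(I)}{\ell(J)} \big)^D [P]_J$.
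\item[ii)] $|e_P(x)-e_P(y)| \le [P]_I$ for $x,y \in I$. The same holds for $x,y \in 3I$, provided $\ell(I) \ge 1$ in the discrete case.
\item[iii)] A ball of radius $R \ge 1$ for $[\,\cdot\,]_I$ contains at most $(3R)^C$ polynomials at mutual distances greater than $1$.
\item[iv)] In the continuous case, $|\av{e_P}_I| \lesssim [P]_I^{-1/D}$.
\item[v)] In the discrete case, $[P]_I \lesssim \max\{1,\ell(I)\}^D$, and for $\ell(I) \ge 1$
$$|\av{e_P}_I| \lesssim [P]_I^{-1/D} + [P]_I/\ell(I).$$
\end{itemize}
\end{lemma}

\begin{proof}
In the continuous case, i) and ii) are elementary, iii) is a volume estimate in the finite dimensional space of polynomials modulo constants, and iv) is the van der Corput estimate \cite[Proposition 2.1]{SW}. Properties i)--iii) pass to the discrete case on choosing minimizing representatives. For ii), observe that $\lfloor y \rfloor \in 3I$ if $y \in 3I$ and $\ell(I) \ge 1$, while $e_P$ is constant on $I$ if $\ell(I)<1$.

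For the first part of v), expand $P$ around an integer point next to $I$ and reduce its coefficients modulo $2\pi$. For the second, a minimizing representative satisfies $|P(y)-P(\lfloor y \rfloor)| \le [P]_I/\ell(I)$ on $I$, and we apply iv) to it.
\end{proof}

\section{A covering inequality}
\label{S2}

By Pisier's theorem \cite{P1}, a superreflexive space has an equivalent norm with
$$\|u\|^q + c\|v\|^q \le \tfrac12 \big( \|u+v\|^q + \|u-v\|^q \big)$$
for some $2 \le q<\infty$ and $c>0$. Averaging its $q$-th power over unimodular scalars makes it a complex norm, and we use it from now on. Given a bounded random vector $\xi$, take $u=\frac12(\E\xi+\xi)$ and $v=\frac12(\E\xi-\xi)$. Since $\E\|u\|^q \ge \|\E\xi\|^q$, we obtain
\begin{equation} \label{Convex}
\|\E\xi\|^q + \kappa \, \E\|\xi-\E\xi\|^q \le \E\|\xi\|^q
\end{equation}
with a constant $0<\kappa \le 1$.

Until the end of Section \ref{S4} we fix $f$ with $\|f\| \le \one_F$ and $|F|<\infty$. A \emph{tile} is a pair $(I,P)$ with $I$ dyadic and $P \in \cQ$. Its \emph{coefficient} is
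$$m(I,P) = \big\| \av{e_Pf}_I \big\|.$$
We say that $(R,Q)$ \emph{$\Lambda$-covers} $(I,P)$ if $I \subset R$ and $[P-Q]_I \le \Lambda$. It then $\Lambda$-covers $(J,P)$ for every $J \subset I$. A family $\cT$ of tiles $\Lambda$-covers $(I,P)$ if one of its members does. We write $|\cT| = \sum_{(R,Q) \in \cT} |R|$.

\begin{proposition} \label{Cover}
For $0<\eps \le 1$ there is a family $\cT$ which $(C/\eps)^D$-covers every tile with $m(I,P)>\eps$ and satisfies
$$|\cT| \le \exp \big( C \log^2 (2/\eps) \big) |F|.$$
\end{proposition}

The proof rests on the fact that a large coefficient at one phase forces an increment in the martingale of a nearby phase.

\begin{lemma} \label{Incr}
Let $\beta>0$ and let $h \ge 1$ be an integer. Suppose that
$$m(J,P) \ge \beta, \qquad |\av{e_{P-Q}}_J| \le \beta/4, \qquad 2^{-h}[P-Q]_J \le \beta/4.$$
Then
$$\big\langle \|\E_{s(J)-h}(e_Qf)\|^q \big\rangle_J \ge m(J,Q)^q + \kappa (\beta/2)^q.$$
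\end{lemma}

\begin{proof}
Put $g=e_Qf$, $u=e_{P-Q}$ and $\E'=\E_{s(J)-h}$. We have
$$\av{e_Pf}_J = \av{(u-\E'u)g}_J + \av{u}_J \av{g}_J + \big\langle u \, (\E'g-\av{g}_J) \big\rangle_J.$$
The first two terms have norm at most $\beta/4$, the first by Lemma \ref{Phases} i) and ii). Hence $\av{\|\E'g-\av{g}_J\|}_J \ge \beta/2$. Now apply \eqref{Convex} to $\E'g$ on $J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Cover}]
Let $\rho = (1+\kappa 2^{-q})^{1/(3q)} \in (1,2)$ and $\beta=\eps/\rho$. Fix $B \ge 2$ such that $[P]_{\widehat{J}} \le B[P]_J$ for all $P$ and $J$. Put $\Lambda=(C_0/\eps)^D$. By Lemma \ref{Phases} we can take $C_0$ so large that $\Lambda \ge B$ and
\begin{equation} \label{Cancel}
[P]_J \ge \Lambda/B \quad \Longrightarrow \quad |\av{e_P}_J| \le \beta/4,
\end{equation}
provided, in the discrete case, that $\ell(J) \ge C_0[P]_J/\eps$. In that case we also arrange that $[P]_J \ge \Lambda/B$ forces $\ell(J) \ge 1$.

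Suppose that $\cT$ is a family which $\Lambda$-covers every tile with coefficient greater than $\rho\eps$. We shall find a family $\cP$ which $\Lambda$-covers every tile with coefficient greater than $\eps$, and such that
\begin{equation} \label{Step}
|\cP| \le (2/\eps)^C \big( |\cT|+|F| \big).
\end{equation}
This is enough. No coefficient exceeds $1$ and $\Lambda$ increases as $\eps$ decreases, so we can start from the empty family and apply \eqref{Step} $O(\log(2/\eps))$ times.

\medskip

\noindent \emph{Selection.} If $m(I,P)>\eps$, then $|F \cap I|>\eps|I|$. Such tiles have bounded size, and there are finitely many of each size. List them by nonincreasing size, and keep a tile if it is not $\Lambda$-covered by those already kept. The resulting family $\cP$ has the required covering property. Moreover,
\begin{equation} \label{Sep}
[P-P']_I > \Lambda \quad \mbox{for distinct } (I,P),(I',P') \in \cP \mbox{ with } I \subset I'.
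\end{equation}

Let $h$ be the least integer with $2^{-h}\Lambda \le \beta/4$, and put
$$\Gamma = B^{h+1}\Lambda + C_1(\Lambda/\eps)^D.$$
We choose $C_1$ so that, in the discrete case, $[P]_{\widehat{J}}>\Gamma$ forces $\ell(J) \ge C_0\Lambda/\eps$. Both $2^h$ and $\Gamma$ are at most $(2/\eps)^C$.

Form $\cT'$ by replacing the cube of each tile in $\cT$ by its $(h+1)$-th ancestor, and by adding the tiles $(R,0)$, where $R$ is a maximal dyadic cube with $|F \cap R|>\eps|R|$. Then
$$|\cT'| \le 2^{(h+1)d}|\cT| + |F|/\eps.$$
In the rest of the proof, \emph{covered} means $\Gamma$-covered by $\cT'$. If $(J,P)$ is not covered, then
\begin{equation} \label{Ahead}
m(J',P) \le \rho\eps \quad \mbox{for all } J' \subset J \mbox{ with } \ell(J') \ge 2^{-h-1}\ell(J).
\end{equation}
Indeed, otherwise some $(R,Q) \in \cT$ would $\Lambda$-cover $(J',P)$. Then $J$ would lie in the $(h+1)$-th ancestor of $R$, with $[P-Q]_J \le B^{h+1}\Lambda$.

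\medskip

\noindent \emph{Good cubes.} Fix $(I,P) \in \cP$. Its \emph{terminal} cubes are the maximal $J \subset I$ for which $(J,P)$ is covered. They form a finite partition of $I$, because $I \subset R$ for one of the added tiles $(R,0)$ and $[P]_J \le \Gamma$ for all small $J \subset I$. A terminal cube $J$ is \emph{good} if $m(J',P) \ge \beta$ for all $J \subset J' \subset I$.

The good cubes fill at least a third of $I$. This is clear if $I$ is terminal. Otherwise, partition $I$ into the maximal cubes which are terminal or have $m(J,P)<\beta$. Those with $m(J,P) \ge \beta$ are good, and they satisfy $m(J,P) \le \rho\eps$ by \eqref{Ahead} applied to their parents. If they occupy a proportion $\theta$ of $I$, the triangle inequality gives
$$\eps < m(I,P) \le \theta\rho\eps + (1-\theta)\eps/\rho.$$
Hence $\theta > 1/(1+\rho) > 1/3$.

\medskip

\noindent \emph{Separation persists.} Suppose that $J$ is good for two distinct tiles $(I,P)$ and $(I',P')$ of $\cP$, say with $I \subset I'$. We claim that
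\begin{equation} \label{Persist}
[P-P']_J > \Lambda.
\end{equation}
If not, let $J'$ be the largest cube with $J \subset J' \subset I$ and $[P-P']_{J'} \le \Lambda$. By \eqref{Sep} we have $J' \ne I$, and therefore $[P-P']_{J'}>\Lambda/B$. The tile $(\widehat{J'},P)$ is not covered, since $J$ is terminal. In particular $[P]_{\widehat{J'}}>\Gamma$, so the proviso in \eqref{Cancel} is met by $P'-P$ on $J'$.

Both $m(J',P)$ and $m(J',P')$ are at least $\beta$. Lemma \ref{Incr} therefore gives a cube $J'' \subset J'$ of side $2^{-h}\ell(J')$ with
$$m(J'',P) \ge (1+\kappa 2^{-q})^{1/q} \beta = \rho^2\eps.$$
This contradicts \eqref{Ahead} for $\widehat{J'}$.

\medskip

\noindent \emph{Counting.} Fix $(R,Q) \in \cT'$. Let $\mathcal{J}(R,Q)$ be the set of cubes $J \subset R$ which are good for some $(I,P) \in \cP$ with $[P-Q]_J \le \Gamma$. By \eqref{Persist} and Lemma \ref{Phases} iii), each $J$ arises from at most $(3\Gamma)^C$ such tiles. Consequently
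$$|\cP| \le 3 (3\Gamma)^C \sum_{(R,Q) \in \cT'} \ \sum_{J \in \mathcal{J}(R,Q)} |J|,$$
and it remains to bound the inner sum by $(2/\eps)^C|R|$. For each $J$ choose one such tile $(I,P)$. There are three possibilities.

a) $[P-Q]_J \le \Lambda/2$. Then $J=R$ or $J=I$, since otherwise $(R,Q)$ would $\Gamma$-cover $(\widehat{J},P)$ with $\widehat{J} \subset I$. The cubes of this kind with $J=I$ are pairwise disjoint, by \eqref{Sep} and the triangle inequality. The contribution is at most $2|R|$.

b) $[P-Q]_J>\Lambda/2$, and $\ell(J) \ge C_0\Gamma/\eps$ if we are in the discrete case. Let $h'$ be the least integer with $2^{-h'}\Gamma \le \beta/4$. By \eqref{Cancel}, Lemma \ref{Incr} applies on $J$ with $h'$ in place of $h$. The function $\phi(s) = \int_R \|\E_s(e_Qf)\|^q$ is nonincreasing for $s \le s(R)$ and takes values in $[0,|R|]$. Cubes not of kind b) contribute nonnegative increments by Jensen's inequality, so
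$$\kappa(\beta/2)^q \sum_{J \text{ of kind b)}} |J| \le \sum_{s \le s(R)} \big( \phi(s-h')-\phi(s) \big) \le h'|R|.$$

c) We are in the discrete case, $[P-Q]_J>\Lambda/2$ and $\ell(J)<C_0\Gamma/\eps$. Here $\ell(J) \ge 1$, so only $O(\log(2/\eps))$ sizes occur. Each contributes at most $|R|$.

This proves \eqref{Step}.
\end{proof}

\section{Decomposition along a fixed phase}
\label{S3}

To control smooth averages we amplify the coefficients. Set
$$\alpha(I,P) = \sup_{h \ge 0} \, 2^{-h\eta/2} \big\langle \|\E_{s(I)-h}(e_Pf)\| \big\rangle_{3I},$$
and note that $\alpha(I,P) \le \av{\one_F}_{3I} \le 1$.

\begin{lemma} \label{Cover2}
For each $j \ge 1$ there is a family $\cT_j$ with $|\cT_j| \le e^{C_2j^2}|F|$ which $\Lambda_j$-covers every tile with $\alpha(I,P)>2^{-j}$. Here $\Lambda_j=2^{C_2j}$.
\end{lemma}

\begin{proof}
Let $H=\lceil 2j/\eta \rceil$. If $\alpha(I,P)>2^{-j}$, there is a dyadic cube $J \subset 3I$ with $2^{-H}\ell(I) \le \ell(J) \le \ell(I)$ and $m(J,P)>2^{-j}$. Take the family of Proposition \ref{Cover} for $\eps=2^{-j}$, and let $(R,Q)$ be a member which covers $(J,P)$. If $R'$ is the $H$-th ancestor of $R$, then $I$ lies in one of the $3^d$ dyadic cubes of side $\ell(R')$ in $3R'$. Also $[P-Q]_I \le 2^{Cj}$ by Lemma \ref{Phases} i). It thus suffices to replace each $R$ by these $3^d$ cubes.
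\end{proof}

\begin{lemma} \label{Smooth}
Let $g=e_Pf$, and let $L \subset 3I$ be dyadic with side $\ell(I)$ or $\ell(I)/2$. Then $\|\av{g}_L\| \lesssim \alpha(I,P)$. If $\Phi: L \to \mathcal{L}(\X,\Y)$ has $\eta$-H\"older seminorm at most $1$, then
$$\Big\| \int_L \Phi \, (g-\av{g}_L) \Big\| \lesssim \ell(L)^\eta |L| \, \alpha(I,P).$$
In particular, $\|T_s(e_Pf)(x)\| \lesssim \alpha(I_s(x),P)$.
\end{lemma}

\begin{proof}
With $s=s(L)$, we have $\av{\|\E_{s-h}g\|}_L \lesssim 2^{h\eta/2}\alpha(I,P)$ for all $h \ge 0$. The integral equals
$$\sum_{h \ge 1} \int_L (\E_{s-h}\Phi-\E_{s-h+1}\Phi) \, \E_{s-h}g,$$
and the first factor is $O(2^{-h\eta}\ell(L)^\eta)$. For the last assertion, split $3I_s(x)$ into $3^d$ cubes and use (K1) and (K2).
\end{proof}

Given a tile $(R,Q)$, a number $\eps>0$ and $x \in R$, define
$$\Theta_{R,Q,\eps}(x) = \sup \Big\| \sum_{s=a}^b T_s(e_Qf)(x) \Big\|.$$
The supremum runs over those $a \le b \le s(R)$ for which $\alpha(I_s(x),Q) \le \eps$ whenever $a \le s \le s(R)$. It is $0$ if there are none.

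\begin{lemma} \label{Tree}
For $t \ge 1$, we have $|\{x \in R : \Theta_{R,Q,\eps}(x)>C_3A\eps t\}| \lesssim e^{-t}|R|$.
\end{lemma}

\begin{proof}
Let $s_0$ be the least index with $K_{s_0} \ne 0$. Let $\mathcal{S}$ consist of the cubes $I \subset R$ with $s(I) \ge s_0$ such that $\alpha(I',Q) \le \eps$ for all $I \subset I' \subset R$. We may assume that $\mathcal{S}$ is not empty. Let $\mathcal{G}$ consist of the dyadic cubes of side $\ell(I)$ contained in $3I$, as $I$ ranges over $\mathcal{S}$.

The family $\mathcal{G}$ is finite, and it contains the parent of each member of side less than $\ell(R)$. Hence the children of its members which are not themselves in $\mathcal{G}$ form a partition $\mathcal{L}$ of $3R$. For $I \in \mathcal{S}$, the cube $3I$ is a union of members of $\mathcal{L}$ smaller than $I$.

Put $g=e_Qf$ and $\widetilde{g} = \sum_{L \in \mathcal{L}} \av{g}_L\one_L$. Lemma \ref{Smooth} gives $\|\widetilde{g}\|_\infty \lesssim \eps$. Together with (K2), it also gives, for $x \in I \in \mathcal{S}$,
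$$\|T_{s(I)}(g-\widetilde{g})(x)\| \lesssim \eps\gamma_I, \qquad \gamma_I = \sum_{L \in \mathcal{L}, \, L \subset 3I} \frac{|L|}{|I|} \Big( \frac{\ell(L)}{\ell(I)} \Big)^\eta.$$
Therefore
$$\Theta_{R,Q,\eps} \le T_R^*\widetilde{g} + C\eps \sum_{I \in \mathcal{S}} \gamma_I\one_I.$$
Lemma \ref{Exp} handles the first term. For each $L$ there are at most $3^d$ cubes $I$ of any given larger size with $L \subset 3I$. Summing a geometric series, we find
$$\sum_{I \in \mathcal{S}, \, I \subset R'} \gamma_I|I| \lesssim |R'|$$
for every dyadic $R'$. Thus the mean and the dyadic BMO norm of $\sum \gamma_I\one_I$ on $R$ are $O(1)$, and the John-Nirenberg inequality applies.
\end{proof}

\section{Removing an exceptional set}
\label{S4}

We now prove the claim of the Introduction, and with it Theorem C. Given $j_0 \ge 1$ and $t \ge 1$, put $t_j=(C_2+1)j^2+t$ and $\Sigma=\Sigma^1 \cup \Sigma^2$, where
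\begin{align*}
\Sigma^1 &= \big\{ M\one_F>2^{1-j_0} \big\}, \\
\Sigma^2 &= \bigcup_{j \ge j_0} \ \bigcup_{(R,Q) \in \cT_j} \big\{ x \in R : \Theta_{R,Q,2^{1-j}}(x)>C_3A \, 2^{1-j}t_j \big\}.
\end{align*}
We have $|\Sigma^1| \lesssim 2^{j_0}|F|$, and $\Sigma^1$ is empty if $j_0=1$. By Lemmas \ref{Cover2} and \ref{Tree},
$$|\Sigma^2| \lesssim \sum_{j \ge 1} e^{C_2j^2-t_j}|F| \lesssim e^{-t}|F|.$$
So $\Sigma$ has the required size.

Fix $x \notin \Sigma$, $P \in \cQ$ and $a \le b$, with $a \ge 0$ in the discrete case. Write $I_s=I_s(x)$. For $a \le s \le b$, let $j(s)$ be the least $j \ge j_0$ such that $\cT_j$ $2\Lambda_j$-covers $(I_s,P)$. If there is none, put $j(s)=\infty$. In that event $\alpha(I_s,P)=0$, and so $T_s(e_Pf)(x)=0$. Covering passes to subcubes, so $j(s)$ is nondecreasing. Hence each nonempty set $\{s : j(s)=j\}$ is an interval $[a_j,b_j]$.

We first observe that, for $s \in [a_j,b_j]$ and $Q \in \cQ$,
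\begin{equation} \label{Key}
[P-Q]_{I_s} \le 1 \quad \Longrightarrow \quad \alpha(I_{s'},Q) \le 2^{1-j} \ \mbox{ for all } s' \ge s.
\end{equation}
For $j=j_0$ this holds because $x \notin \Sigma^1$. If it failed for some $j>j_0$, then $\cT_{j-1}$ would $\Lambda_{j-1}$-cover $(I_{s'},Q)$, and hence $(I_s,Q)$. It would then $2\Lambda_{j-1}$-cover $(I_s,P)$, contrary to the definition of $j(s)$.

Choose $(R,Q) \in \cT_j$ which $2\Lambda_j$-covers $(I_{b_j},P)$, and an integer $h_j \lesssim j$ with $2^{1-h_j}\Lambda_j \le 2^{-j}$. We split the sum over $[a_j,b_j]$ into three parts.

\begin{itemize}
\item[a)] \emph{The top scales.} By Lemma \ref{Smooth}, and \eqref{Key} for the phase $P$ itself, each term with $s>b_j-h_j$ is $O(2^{-j})$. These terms contribute $O(j2^{-j})$.

\item[b)] \emph{The change of phase.} For $a_j \le s \le b_j-h_j$, Lemma \ref{Phases} i) and ii) give
$$\big\| T_s(e_Pf)(x) - e_{P-Q}(x)T_s(e_Qf)(x) \big\| \lesssim [P-Q]_{I_s} \le 2^{-j}2^{s-b_j+h_j}.$$
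These errors add up to $O(2^{-j})$.

\item[c)] \emph{The fixed phase.} If $a_j \le b_j-h_j$, we may use \eqref{Key} with $s=a_j$. Since $x \notin \Sigma^2$, it yields
$$\Big\| \sum_{s=a_j}^{b_j-h_j} T_s(e_Qf)(x) \Big\| \le \Theta_{R,Q,2^{1-j}}(x) \lesssim A \, 2^{-j}(j^2+t).$$
\end{itemize}
Summing over $j \ge j_0$ gives $\cC f(x) \lesssim A \, 2^{-j_0}(j_0^2+t)$. This proves the claim and Theorem C. \qed

\begin{remark}
\emph{For small $\lambda$ we have obtained $|\{\cC f>A\lambda\}| \lesssim \lambda^{-1}\log^2(2/\lambda)|F|$. For linear phases on the line, the estimate in \cite{DP} has a single logarithm. We make no claim of optimality near $L_1$.}
\end{remark}

\section{Polynomial Carleson operators and growth of Fourier series}
\label{S5}

Fix a smooth, radially nonincreasing function $\varphi$ which equals $1$ for $|z| \le \frac12$ and vanishes for $|z| \ge 1$. Put $\psi_s(z)=\varphi(2^{-s}z)-\varphi(2^{1-s}z)$. The kernels below satisfy (K1) and (K2) after multiplication by a fixed constant, which we omit.

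\begin{proof}[Proof of Theorem A]
UMD spaces are superreflexive \cite{P2}. Take $\Y=\X$ and $K_s(x,y)=K(x,y)\psi_s(x-y)$ for $|s| \le S$. The sum of these kernels satisfies the Calder\'on-Zygmund estimates uniformly in $S$. It is an average of truncations of $K$, so it is also uniformly bounded on $L_2(\R^d)$. By Figiel's theorem \cite{Fi}, an operator with these two properties is bounded on $L_2(\R^d;\X)$, with a norm controlled by these bounds and by $\X$. Hence (K3) holds uniformly in $S$. Every sharp truncation differs from a sum of consecutive $T_s$ by $O(M\|f\|)$. Theorem C and the limit $S \to \infty$ give the continuous statement.

For the discrete statement use $0 \le s \le S$, and extend $f$ to $\R^d$ as $f(\lfloor y \rfloor)$. By (K2),
\begin{equation} \label{Riemann}
\Big\| T_s(e_Pf)(x) - \sum_{k \in \Z^d} K_s(\lfloor x \rfloor,k) e^{iP(k)} f(k) \Big\| \lesssim 2^{-s\eta} M\|f\|(x).
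\end{equation}
These errors are summable, and $\sum_{s \ge 0}\psi_s=1$ on $\Z^d \setminus \{0\}$. We conclude as before from the discrete case of Theorem C.
\end{proof}

\begin{proof}[Proof of the Corollary]
We may assume $p<\infty$. Fix $D$ and $0<\delta<1$. Let $\chi$ be smooth, even, nonincreasing on $\R_+$, equal to $1$ on $[-1,1]$ and supported in $[-1-\delta,1+\delta]$. Take $\X=\mathbb{C}$, and let $\Y$ be the space of sequences $(y_N)_{N \ge 1}$ normed by $|y_1|$ plus their $3$-variation. For $0 \le s \le S$ put
$$K_s(x,y) = \frac{\psi_s(x-y)}{x-y} \Big( \chi \Big( \frac{x-y}{N} \Big) \Big)_{N \ge 1}.$$
Conditions (K1) and (K2) hold with constants depending on $\delta$, because $\chi(u)$ and $u\chi'(u)$ have bounded variation.

The $N$-th coordinate of $T$ is an average of Hilbert transforms truncated to $u<|x-y|<\min\{v,wN\}$, over a probability measure in $(u,v,w)$ independent of $N$. The maximal function and the $3$-variation of the truncated Hilbert transforms are bounded on $L_2(\R)$ \cite{CJRW}. Hence (K3) holds uniformly in $S$. Theorem C and \eqref{Riemann} show that
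$$g \mapsto \sup_{\deg P \le D} \Big\| \Big( \sum_{k \ne 0} \chi \Big( \frac{k}{N} \Big) \frac{e^{iP(k)}}{k} g(\cdot+k) \Big)_{N \ge 1} \Big\|_\Y$$
is bounded on $\ell_p(\Z)$. By Calder\'on's transference principle \cite{Cal}, the same expression with $f(\tau^k\omega)$ in place of $g(\cdot+k)$ is finite almost everywhere. At such a point $\omega$, the smoothly truncated sums converge for all $P$ of degree at most $D$.

They differ from the sums in the statement by at most
$$\frac1N \sum_{N<|k| \le (1+\delta)N} |f(\tau^k\omega)|.$$
By Birkhoff's theorem, this tends almost everywhere to $2\delta$ times the conditional expectation of $|f|$ on the invariant sets. Let $\delta \to 0$ and $D \to \infty$ along sequences.
\end{proof}

\begin{proof}[Proof of Theorem B]
Write $L_n=L_n(\X) \ge 1$. Take $d=D=1$, $K_s(x,y)=\psi_s(x-y)/(x-y)$, and $H_\sigma=\sum_{s=-\sigma}^{-2}T_s$ for $\sigma \ge 2$. Extend $f$ periodically to $[-1,2]$ and by zero elsewhere. The Dirichlet kernel is $\sin(2\pi nz)/(\pi z)+O(1)$ on $|z| \le \frac12$. Hence, for $x \in [0,1]$ and $2^\sigma \le n<2^{\sigma+1}$,
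\begin{equation} \label{Dir}
\|S_nf(x)\| \lesssim M\|f\|(x) + \sum_{\pm} \big\| H_\sigma(e^{\pm 2\pi in \, \cdot}f)(x) \big\|.
\end{equation}
The sums with $n<4$ are $O(M\|f\|)$.

We next check that
\begin{equation} \label{Norm}
\|H_\sigma\|_{L_2(\R;\X) \to L_2(\R;\X)} \lesssim L_{2^\sigma}.
\end{equation}
Put $N=2^\sigma$. For $n \le N$, the intervals $[1,n]$ and $[-n,-1]$ are translates of symmetric intervals of integers, up to one point. So the conjugate partial sums of order at most $N$ have norm $O(L_N)$ on $L_2(\T;\X)$, and so does their mean. Its kernel is $O(N)$ and equals
$$\cot \pi z - \frac{\sin 2\pi(N+1)z}{2(N+1)\sin^2 \pi z}.$$
It differs from the kernel of $H_\sigma/\pi$ by a function of $L_1(\T)$ norm $O(1)$. Since the latter kernel is supported in $[-\frac14,\frac14]$, localization to intervals of length $\frac12$ gives \eqref{Norm}.

Suppose first that $\X$ is not superreflexive. By James's characterization \cite[Chapter 11]{P2}, there is $\theta>0$ with the following property. For every $m$ there are vectors $x_1,\ldots,x_m$ and real-linear functionals $x_1^*,\ldots,x_m^*$, all of norm at most $1$, such that $x_i^*(x_k)$ equals $\theta$ for $i \le k$ and $0$ for $i>k$. Take $m>2^{\sigma+2}$ and $g(y)=x_{\lceil my \rceil}\one_{(0,1]}(y)$. Then
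$$\Big| \int_0^1 x^*_{\lceil mx \rceil} \big( H_\sigma g(x) \big) \, dx \Big| = \theta \int_0^1 \frac{1-z}{z} \sum_{s=-\sigma}^{-2} \psi_s(z) \, dz \gtrsim \theta\sigma.$$
By \eqref{Norm}, $L_{2^\sigma} \gtrsim \theta\sigma$. The right side of \eqref{Dir} is always $O(\sigma M\|f\|)$, so the maximal inequality follows.

Now let $\X$ be superreflexive, with a norm satisfying \eqref{Convex}. Fix $S$ and put
$$E_j = \big\{ -S \le s \le -2 : 2^j \le L_{2^{-s}}<2^{j+1} \big\}, \qquad U_j=\sum_{s \in E_j}T_s \qquad (j \ge 0).$$
The nonempty sets $E_j$ are disjoint intervals $[a_j,b_j]$. By \eqref{Norm}, $U_j$ has norm $O(2^j)$ on $L_2(\R;\X)$. By Theorem C, the same is true on $L_q(\R;\X)$.

For $s \ge a$, the smoothness of $K_s$ gives $\|T_s(g-\E_ag)\|_q \lesssim 2^{a-s}\|g\|_q$. For $s \le b$, the function $T_s\E_bg$ vanishes at distance more than $2^s$ from $2^b\Z$, because $K_s$ is odd. Thus $\|T_s\E_bg\|_q \lesssim 2^{(s-b)/q}\|g\|_q$. It follows that
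$$\|U_jg\|_q \lesssim 2^j \|\E_{a_j}g-\E_{b_j}g\|_q + \|g\|_q.$$
By \eqref{Convex} and telescoping, $\sum_j \|\E_{a_j}g-\E_{b_j}g\|_q^q \le \kappa^{-1}\|g\|_q^q$. Hence $(2^{-j}U_j)_j$ is bounded from $L_q(\R;\X)$ to $L_q(\R;\ell_\infty(\X))$, uniformly in $S$.

Apply Theorem C to this operator, with $\Y=\ell_\infty(\X)$, and let $\cC$ be the resulting maximal operator. If $-\sigma \in E_j$ and $2^\sigma \le n<2^{\sigma+1}$, then
$$\big\| H_\sigma(e^{\pm 2\pi in \, \cdot}f) \big\| \le \sum_{i \le j} 2^i \, \cC f \le 2L_n \, \cC f.$$
We insert this in \eqref{Dir} and let $S \to \infty$ to obtain the maximal inequality. If $L_n \to \infty$, the relation $\|S_nf(x)\|=o(L_n)$ holds for trigonometric polynomials, and the maximal inequality extends it to all of $L_p(\T;\X)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Cal} A.P. Calder\'on, Ergodic theory and translation-invariant operators. Proc. Nat. Acad. Sci. USA \textbf{59} (1968), 349--353.

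\bibitem{CJRW} J.T. Campbell, R.L. Jones, K. Reinhold and M. Wierdl, Oscillation and variation for the Hilbert transform. Duke Math. J. \textbf{105} (2000), 59--83.

\bibitem{C} L. Carleson, On convergence and growth of partial sums of Fourier series. Acta Math. \textbf{116} (1966), 135--157.

\bibitem{CJOW} J. Chang, Y. Jiao, A. Os\k{e}kowski and L. Wu, A variation norm Carleson theorem for Walsh-Fourier series in UMD spaces. arXiv:2611.40923.

\bibitem{DP} F. Di Plinio, Carleson's theorem in every UMD space. arXiv:2612.09966.

\bibitem{Fi} T. Figiel, Singular integral operators: a martingale approach. Geometry of Banach spaces (Strobl, 1989), London Math. Soc. Lecture Note Ser. \textbf{158} (1990), 95--110.

\bibitem{Hun} R.A. Hunt, On the convergence of Fourier series. Orthogonal expansions and their continuous analogues, Southern Illinois Univ. Press (1968), 235--255.

\bibitem{HL} T. Hyt\"onen and M. Lacey, Pointwise convergence of vector-valued Fourier series. Math. Ann. \textbf{357} (2013), 1329--1361.

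\bibitem{Kr} B. Krause, Discrete analogues in harmonic analysis: a theorem of Stein-Wainger. J. Funct. Anal. \textbf{287} (2024).

\bibitem{KR} B. Krause and J. Roos, Discrete analogues of maximally modulated singular integrals of Stein-Wainger type. J. Eur. Math. Soc. \textbf{24} (2022), 3183--3213.

\bibitem{LT} M. Lacey and E. Terwilleger, A Wiener-Wintner theorem for the Hilbert transform. Ark. Mat. \textbf{46} (2008), 315--336.

\bibitem{Lie} V. Lie, The polynomial Carleson operator. Ann. of Math. \textbf{192} (2020), 47--163.

\bibitem{PSX} J. Parcet, F. Soria and Q. Xu, On the growth of vector-valued Fourier series. Indiana Univ. Math. J. \textbf{62} (2013), 1765--1784.

\bibitem{P1} G. Pisier, Martingales with values in uniformly convex spaces. Israel J. Math. \textbf{20} (1975), 326--350.

\bibitem{P2} G. Pisier, Martingales in Banach spaces. Cambridge Univ. Press, 2016.

\bibitem{RdF} J.L. Rubio de Francia, Martingale and integral transforms of Banach space valued functions. Lecture Notes in Math. \textbf{1221} (1986), 195--222.

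\bibitem{Sj} P. Sj\"olin, Convergence almost everywhere of certain singular integrals and multiple Fourier series. Ark. Mat. \textbf{9} (1971), 65--90.

\bibitem{SW} E.M. Stein and S. Wainger, Oscillatory integrals related to Carleson's theorem. Math. Res. Lett. \textbf{8} (2001), 789--800.

\bibitem{ZK} P. Zorin-Kranich, Maximal polynomial modulations of singular integrals. Adv. Math. \textbf{386} (2021), 107832.

\end{thebibliography}

\end{document}
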